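\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fld}{\Bbbk}
\newcommand{\AR}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ap}{\operatorname{Ap}}
\newcommand{\Defn}[1]{\textbf{#1}}

\title{Valleys in the $h$-vectors of Gorenstein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the conjecture of Hibi and Stanley that standard graded Gorenstein domains have unimodal $h$-vectors. Up to an additive constant, the entries $h_2,\dots,h_{s-2}$ can be any symmetric sequence of integers, already for semigroup algebras of dimension two over any field. The conjecture therefore holds in socle degree $s$ exactly when $s\le 5$. For $s\ge 8$ it fails even for smooth curves.
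\end{abstract}

\maketitle

\section{Semigroup algebras and Gorenstein domains}\label{sec:intro}

Let $R$ be a Cohen--Macaulay algebra of dimension $d$ over a field $\fld$ that is \Defn{standard graded}, that is, generated by finitely many elements of degree one. Its Hilbert series is
\[
\sum_{i\ge0}(\dim R_i)\,t^i\ =\ \frac{h_0+h_1t+\dots+h_st^s}{(1-t)^d},\qquad h_s\neq0 .
\]
We call $(h_0,\dots,h_s)$ the \Defn{$h$-vector} and $s$ the \Defn{socle degree}. The $h$-vector is the Hilbert function of any \Defn{Artinian reduction} $\AR$, the quotient of $R$ by a linear system of parameters. If $R$ is Gorenstein, then $h_i=h_{s-i}$.

Adiprasito, Papadakis, Petrotou and Steinmeyer \cite{APPS,APP} treated the semigroup algebra of a reflexive lattice polytope with the integer decomposition property. They showed that in characteristic $0$ or $2$ its generic Artinian reduction has the Lefschetz property. Its $h$-vector is therefore \Defn{unimodal}: it first weakly increases and then weakly decreases. This is a special case of the following conjecture, whose remaining cases are the first open problem listed in \cite{APPS}.

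\begin{conj}[{Hibi \cite[Conjecture 1.5]{Hibi}, Stanley \cite[Conjecture 4(a)]{Sta89}}]\label{conj}
Every standard graded Gorenstein domain has a unimodal $h$-vector.
\end{conj}

We show that the conjecture is false. For a finite set $A\subset\Z$, put
\[
\fld[A]\ :=\ \fld[u^av: a\in A]\ \subset\ \fld[u^{\pm1},v],
\]
graded by the exponent of $v$. This is a standard graded domain. Its monomials of degree $j$ correspond to the elements of the \Defn{sumset} $jA:=A+\dots+A$, where $0A:=\{0\}$.

\begin{thm}\label{thm:main}
Let $s\ge4$, and let $c_2,\dots,c_{s-2}$ be any integers with $c_i=c_{s-i}$. For every sufficiently large integer $C$ there is a finite set $A\subset\Z$ such that, over every field, $\fld[A]$ is a Gorenstein domain of dimension two and socle degree $s$ with
\[
h_i\ =\ C+c_i\qquad\text{for all }2\le i\le s-2 .
\]
\end{thm}

So there are counterexamples for every $s\ge6$, and as $s$ grows they can have any number of valleys. Here is one. Let $U=\{0,1,5,25\}$, and let $A$ consist of $0$ and the numbers
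\begin{align*}
&5(1609-y) &&\text{with } 0\le y\le200 \text{ and } y\notin U+U+U+U,\\
&5x &&\text{with } 1610\le x\le 3219,\\
&8046+5x &&\text{with } x\in U \text{ or } 201\le x\le402 .
\end{align*}
Then $\fld[A]$ is Gorenstein with $h$-vector
\begin{equation}\label{eq:example}
(1,\ 1981,\ 4044,\ 4043,\ 4044,\ 1981,\ 1).
\end{equation}

The range in Theorem~\ref{thm:main} is optimal, since $h_1\le h_2$ for every Gorenstein domain with $s\ge3$ (Proposition~\ref{prp:sharp}). We obtain a complete answer in terms of the socle degree.

\begin{cor}\label{cor:range}
Over any field, Conjecture~\ref{conj} holds in socle degree $s$ if and only if $s\le5$.
\end{cor}

These semigroup algebras are not normal. Adding normality to the hypotheses does not repair the conjecture.

\begin{thm}\label{thm:smooth}
Let $s\ge6$, and let $c_3,\dots,c_{s-3}$ be any integers with $c_i=c_{s-i}$. There are an integer $C$ and a smooth connected complex projective curve whose homogeneous coordinate ring is a normal Gorenstein domain of socle degree $s$ with
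\[
h_i\ =\ C+c_i\qquad\text{for all }3\le i\le s-3 .
\]
In particular, Conjecture~\ref{conj} fails for normal domains in every socle degree $s\ge8$.
\end{thm}

The theorem of \cite{APPS} concerns rings that are standard graded, Gorenstein, normal and toric. Musta\c t\u a and Payne \cite{MP} showed that the first hypothesis is needed, and Conca, Singh and Varbaro \cite{CSV} gave further normal Gorenstein examples that are not standard graded. Ferroni \cite{Ferroni} showed that the second is needed, and that unimodality cannot be strengthened to log-concavity. Theorems~\ref{thm:main} and~\ref{thm:smooth} show that neither of the last two can be dropped.

On the positive side, the characteristic two method has been extended by Adiprasito, Katz, Oba, Papadakis and Petrotou \cite{AKOPP}, and by Hibi and Miyashita \cite{HM}, who cover all $F$-pure nearly Gorenstein algebras in that characteristic. The latter paper records Conjecture~\ref{conj} as open and proposes it for nearly Gorenstein domains. Our examples refute that version as well.

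The starting point of our construction is Stanley's Artinian example with $h$-vector $(1,13,12,13,1)$ \cite[Example 4.3]{Sta78}; see also \cite{BI}. He adjoins to an algebra its dual module as an ideal of square zero, which adds a Hilbert function to its own reverse. Such a ring is never a domain. We produce the same sum as a small correction to a long constant stretch of the $h$-vector. The constant stretch comes from a branched cover of a curve polarized in very large degree, and the branching replaces the nilpotent elements. In the semigroup case, the cover is a relative of the numerical duplication of D'Anna and Strazzanti \cite{DS}, which Oneto, Strazzanti and Tamone \cite{OST} used to find Gorenstein local rings with decreasing Hilbert function.

Section~\ref{sec:growth} states two more general theorems and draws the consequences for Lefschetz properties. Section~\ref{sec:add} reduces Theorems~\ref{thm:main} and~\ref{thm:smooth} to them. The two constructions are carried out in Sections~\ref{sec:monomial} and~\ref{sec:covers}, and Section~\ref{sec:open} lists what remains open.

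\section{Growth sequences and the Lefschetz property}\label{sec:growth}

From now on we fix $s\ge4$ and write $\sigma:=s-2$. All intervals are intervals of integers.

We call a finite set $U\subset\Z_{\ge0}$ with $0\in U$ \Defn{saturated} if, for all $y\in\Z$ and $0\le j<\sigma$,
\[
y+U\subset(j+1)U\quad\Longrightarrow\quad y\in jU .
\]
Its \Defn{growth sequence} is $\delta_j:=|jU|-|(j-1)U|$ for $j\ge1$, with $\delta_0:=1$.

\begin{thm}\label{thm:transfer}
Let $U$ be saturated, with growth sequence $\delta$. For every sufficiently large integer $C$ there is a finite set $A\subset\Z$ such that, over every field, $\fld[A]$ is Gorenstein of dimension two and socle degree $s$, and
\[
h_i\ =\ C+\delta_i+\delta_{s-i}\qquad\text{for }2\le i\le s-2 .
\]
Moreover, $\fld[A]$ has a graded quotient that agrees with $\fld[U]$ in degrees at most~$\sigma$.
\end{thm}

For the geometric version, let $W$ be a smooth connected complex projective variety, and let $L$ be a nontrivial globally generated line bundle on $W$. We write line bundles additively, and a product of spaces of sections means the span of the products. We call $(W,L)$ an \Defn{admissible pair} if $H^0(L)^j=H^0(jL)$ for all $j\le\sigma$. Its growth sequence is $\delta_j:=h^0(jL)-h^0((j-1)L)$.

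\begin{thm}\label{thm:transfersmooth}
Let $s\ge6$, and let $\delta$ be the growth sequence of an admissible pair. There are an integer $C$ and a smooth connected complex projective curve whose homogeneous coordinate ring is normal and Gorenstein of socle degree $s$, with
\[
h_i\ =\ C+\delta_i+\delta_{s-i}\qquad\text{for }3\le i\le s-3 .
\]
\end{thm}

A strictly convex growth sequence thus yields a valley. The pair $(\PP^3,\OO(1))$ has $\delta_j=\binom{j+2}{2}$, so for $s=8$ it gives a smooth curve with
\[
(h_3,h_4,h_5)\ =\ (C+31,\ C+30,\ C+31).
\]
Saturated sets with the same growth come from expansions in base $b$.

\begin{lem}\label{lem:digits}
For $b\ge2$ and $r\ge1$, the set $U=\{0,1,b,\dots,b^r\}$ is saturated, and
\[
\sum_{j\ge0}\delta_jt^j\ =\ \frac{(1+t+\dots+t^{b-1})^r}{1-t}.
\]
\end{lem}

\begin{proof}
For $y\ge0$, let $\lambda(y)$ be the least number of nonzero elements of $U$, with repetition, that sum to $y$. Then $jU=\{y\ge0:\lambda(y)\le j\}$. A shortest representation uses each of $1,b,\dots,b^{r-1}$ fewer than $b$ times, and $y$ has exactly one representation of this kind. This gives the series, and it shows that $\lambda(y+b^r)=\lambda(y)+1$. If $y+U\subset(j+1)U$, then $y\ge0$ and $\lambda(y+b^r)\le j+1$, so $y\in jU$.
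\end{proof}

An Artinian graded algebra $\AR$ has the \Defn{weak Lefschetz property} if multiplication by some linear form has maximal rank from $\AR_i$ to $\AR_{i+1}$ for every $i$. This property fails one socle degree earlier than unimodality does.

\begin{cor}\label{cor:wlp}
For every $s\ge5$ there is a set $A\subset\Z$ such that, over every field, $\fld[A]$ is Gorenstein of socle degree $s$ and none of its Artinian reductions has the weak Lefschetz property.
\end{cor}

\begin{proof}
The weak Lefschetz property implies unimodality, so Theorem~\ref{thm:main} settles the case $s\ge6$. For $s=5$, apply Theorem~\ref{thm:transfer} to $U=\{0,1,4,16\}$. By Lemma~\ref{lem:digits}, $\fld[U]$ agrees with a polynomial ring in four variables up to degree $3$. Hence the quotient of $\fld[A]$ by any three linear forms is nonzero in degree $3$. So in any Artinian reduction, no linear form maps $\AR_2$ onto $\AR_3$, although $h_2=h_3$.
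\end{proof}

This gives a negative answer to Braun's question \cite{Braun} on Lefschetz properties of Gorenstein domains. A general hyperplane section of a curve from Theorem~\ref{thm:smooth} is a reduced arithmetically Gorenstein set of points with the same $h$-vector. So the corresponding question of Migliore and Nagel \cite[Question 3.8]{MN} has a negative answer too. Both questions are listed as open in \cite[Section 1]{AKOPP}.

It remains to see that $h_1$ cannot be included in Theorem~\ref{thm:main}. Inequalities of the following kind go back to Eisenbud and Harris in characteristic zero; see \cite{Sta91}. To cover all fields we use Kneser's theorem for field extensions, due in this generality to Bachoc, Serra and Z\'emor \cite{BSZ}. It states that a nonzero finite-dimensional $\fld$-subspace $V$ of an extension field $K$ satisfies
\[
\dim V^2\ \ge\ 2\dim V-\dim\{x\in K: xV^2\subset V^2\}.
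\]

\begin{prp}\label{prp:sharp}
A standard graded Gorenstein domain $R$ of socle degree at least $3$ satisfies $h_1\le h_2$.
\end{prp}

\begin{proof}
Suppose first that $\dim R\ge2$. Let $x_1,\dots,x_N$ be a basis of $R_1$, and put $\theta=\sum a_ix_i$ with indeterminates $a_i$. Since $R$ has depth at least two, $x_1,\theta$ is a regular sequence in $R[a]$. Its members are homogeneous, so $\theta,x_1$ is regular as well. Thus $R[a]/(\theta)$ embeds into its localization at $x_1$, which is a polynomial ring over $R[1/x_1]$. It follows that $(R\otimes\fld(a))/(\theta)$ is a Gorenstein domain of smaller dimension with the same $h$-vector.

We may therefore assume that $\dim R=1$. Choose $0\ne\theta\in R_1$. The degree zero part $K$ of $R[1/\theta]$ is a finite field extension of $\fld$, and the subspace $V=R_1/\theta$ satisfies $\dim V^i=h_0+\dots+h_i$. Since $h_s=1$, the space $V^{s-1}$ is a hyperplane in $K$. The stabilizer of $V^2$ is an intermediate field, and it also stabilizes $V^{s-1}=V^2V^{s-3}$. It therefore acts on the line $K/V^{s-1}$ and must equal $\fld$. Kneser's theorem now gives $1+h_1+h_2\ge2(1+h_1)-1$.
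\end{proof}

Together with the symmetry $h_i=h_{s-i}$, this proves Conjecture~\ref{conj} for $s\le5$. So Corollary~\ref{cor:range} follows from Theorem~\ref{thm:main}.

\section{Addition of growth sequences}\label{sec:add}

To realize arbitrary sequences, we show that growth sequences can be added, up to a linear error.

\begin{lem}\label{lem:add}
Let $\delta$ and $\delta'$ be growth sequences of saturated sets. Then there are constants $\alpha,\beta$ and a saturated set whose growth sequence equals
\[
\delta_j+\delta'_j+\alpha j+\beta\qquad\text{for }2\le j\le\sigma .
\]
The same holds for admissible pairs.
\end{lem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:smooth}, given Theorems~\ref{thm:transfer}, \ref{thm:transfersmooth} and Lemma~\ref{lem:add}]
Consider the second differences
\[
\varepsilon_j\ :=\ \delta_j-2\delta_{j-1}+\delta_{j-2},\qquad 4\le j\le\sigma .
\]
By Lemma~\ref{lem:add}, the vectors $\varepsilon$ that arise from saturated sets are closed under addition. So are those that arise from admissible pairs. We use two kinds of building blocks.

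The set $\{0,1,b,b^2\}$ with $b>\sigma$ and the pair $(\PP^3,\OO(1))$ both have $\delta_j=\binom{j+2}2$ for $j\le\sigma$. They give $\varepsilon=(1,\dots,1)$.

For $4\le e\le\sigma$, the set $\{0,1,e\}$ and a smooth plane curve of degree $e$ with $\OO(1)$ both have $\delta_j=\min(j+1,e)$. They give $\varepsilon_e=-1$ and $\varepsilon_j=0$ for $j\ne e$.

Every integer vector is a sum of these vectors, so $\varepsilon$ can be prescribed freely in both settings. Now put $b_i:=\delta_i+\delta_{s-i}$. Then
\[
b_i-b_{i-1}\ =\ -\sum_{j=i+1}^{s+1-i}\varepsilon_j\qquad\text{for }3\le i\le\lfloor s/2\rfloor .
\]
The term $\varepsilon_{s+1-i}$ occurs in the equation for $i$ and in no equation with a larger index. Working downwards from $i=\lfloor s/2\rfloor$, we can therefore choose $\varepsilon$ so that $b_i-b_{i-1}=c_i-c_{i-1}$ throughout. (For Theorem~\ref{thm:smooth}, set $c_2=c_{s-2}=0$.) By symmetry, $b_i-c_i$ is then constant for $2\le i\le s-2$, and Theorems~\ref{thm:transfer} and~\ref{thm:transfersmooth} apply.
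\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:add} for sets]
Let $U$ and $V$ be saturated. Choose $p>(\sigma+1)\max(U\cup V)$ and put
\[
S\ :=\ U\ \cup\ [p,3p]\ \cup\ (4p-V).
\]
We claim that, for $1\le j\le\sigma$, there is a disjoint decomposition
\[
jS\ =\ jU\ \cup\ [p,(4j-1)p]\ \cup\ (4jp-jV).
\]
Indeed, a sum of $j$ elements of $S$ is at least $p$ unless all summands lie in $U$. It is at most $(4j-1)p$ unless all summands lie in $4p-V$. As $0,4p\in S$, the set $jS$ contains $[p,3p]+4ip$ for $0\le i\le j-1$ and $[2p,6p]+4ip$ for $0\le i\le j-2$, and these cover the middle interval. So $S$ has growth sequence $\delta_j+\delta'_j+4p$ for $2\le j\le\sigma$.

To see that $S$ is saturated, let $y+S\subset(j+1)S$ with $0\le j<\sigma$. Then $0\le y\le4jp$, which settles the case $j=0$. Let $j\ge1$. If $y$ lies in $[p,(4j-1)p]$, there is nothing to prove. If $y<p$, then $y\in(j+1)U$, so $y+U\subset[0,p-1]$ by the choice of $p$. Hence $y+U\subset(j+1)U$, and $y\in jU$. The case $y>(4j-1)p$ follows by the reflection $x\mapsto4p-x$, which exchanges the roles of $U$ and $V$.
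\end{proof}

For pairs we need two classical facts, which are used again in Section~\ref{sec:covers}.

\begin{lem}\label{lem:classical}
Let $W$ be a smooth connected complex projective variety of positive dimension, and fix finitely many line bundles $M$ on $W$.
\begin{enumerate}
\item There is a smooth connected curve $T\subset W$ such that all restriction maps $H^0(W,M)\to H^0(T,M)$ are bijective.
\item Let $W$ be a curve and $M$ globally generated. If $H^1(G-M)=0$, then $H^0(G)H^0(M)=H^0(G+M)$. If $\deg G$ is sufficiently large, then for all $i\ge1$
\[
H^0(G)^iH^0(M)=H^0(iG+M)\quad\text{and}\quad H^1(iG+M)=0 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $\dim W\ge2$, take a general divisor $Z$ in a high multiple of an ample class. It is smooth and connected, and $H^0(M-Z)=H^1(M-Z)=0$ by Serre duality and Serre vanishing. Replace $W$ by $Z$ and repeat.

(2) The first claim is clear for trivial $M$. Otherwise it is the base point free pencil trick: two sections of $M$ without common zeros give an exact sequence $0\to G-M\to G^{\oplus2}\to G+M\to0$. For the second claim, apply the first to $iG$, and use that $H^0(G)^i=H^0(iG)$ when $\deg G\ge2g+1$, where $g$ is the genus \cite{Mumford}.
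\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:add} for pairs]
Let $(W_1,L_1)$ and $(W_2,L_2)$ be admissible. By Lemma~\ref{lem:classical}(1), applied to $W_1\times W_2$, we may assume that $W_1=W_2=T$ is a curve. Choose a line bundle $G$ of large degree on $T$, and a section $f$ of $2G-L_1-L_2$ with simple zeros. Consider the $\PP^2$-bundle over $T$ on which $\OO(1)$ has direct image $G\oplus L_1\oplus L_2$, with fibre coordinates $w,z_1,z_2$. Let $W$ be the conic bundle
\[
z_1z_2\ =\ fw^2 .
\]
It is connected, and it is smooth because the zeros of $f$ are simple. The bundle $\OO_W(1)$ is nontrivial and globally generated, and
\[
H^0(W,\OO(j))\ =\ \bigoplus_{\substack{i+j_1+j_2=j\\ j_1j_2=0}}H^0(T,\,iG+j_1L_1+j_2L_2)\;w^iz_1^{j_1}z_2^{j_2},
\]
where $i,j_1,j_2\ge0$. By Lemma~\ref{lem:classical}(2), the pair $(W,\OO(1))$ is admissible, and the line bundles with $i\ge1$ have no $H^1$. By Riemann--Roch, for $j\ge1$ the total dimension of the summands with $i\ge1$ is a polynomial in $j$ of degree at most two. The summands with $i=0$ contribute $h^0(jL_1)+h^0(jL_2)$. Taking differences proves the lemma.
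\end{proof}

\section{Duality for the monomial curve}\label{sec:monomial}

We now prove Theorem~\ref{thm:transfer}. Let $U$ be saturated and put $m:=\max U$. Applying the definition $j$ times shows that, for $0\le j\le\sigma$,
\begin{equation}\label{eq:cancel}
y+jU\subset\sigma U\quad\Longrightarrow\quad y\in(\sigma-j)U .
\end{equation}
Choose an integer $p>2\sigma m$, put $F:=2\sigma p+1$, and let $D$ be any integer with $D\ge2F+1$. The set $T:=U\cup[p,2p]$ satisfies
\begin{equation}\label{eq:T}
jT\ =\ jU\ \cup\ [p,2jp]\qquad\text{for }0\le j\le\sigma .
\end{equation}
Here the union is disjoint, and the interval is empty for $j=0$.

We extend the sets $jT$ to a self-dual family. For $0\le j\le\sigma$, define $E_j\subset\Z$ separately on three ranges:
\[
x\in E_j\quad:\Longleftrightarrow\quad
\begin{cases}
x\in jU & \text{if } x<p,\\
x\le 2jp & \text{if } p\le x\le F-p,\\
F-x\notin(\sigma-j)U & \text{if } x>F-p .
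\end{cases}
\]
Each $E_j$ consists of nonnegative integers and contains every $x>F$. Put $B:=E_0\cap[0,D]$, so that $B\supset\{0\}\cup[F+1,D]$.

\begin{lem}\label{lem:E}
For $0\le j\le\sigma$, the following hold.
\begin{enumerate}
\item $x\in E_j$ if and only if $F-x\notin E_{\sigma-j}$.
\item $E_j+E_0\subset E_j$.
\item $jT+iB=E_j\cap[0,\,2jp+iD]$ for all $i\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $x\mapsto F-x$ exchanges the first and third ranges, where the claim is the definition. It preserves the second range, and there $x\le2jp$ is equivalent to $F-x>2(\sigma-j)p$.

(2) A nonzero element of $E_0$ has the form $F-y$ with $y<p$ and $y\notin\sigma U$. For $x\in E_j$, the sum $F-(y-x)$ lies in the third range. If it were not in $E_j$, then $y-x\in(\sigma-j)U$. This forces $x\le y<p$, hence $x\in jU$ and $y\in\sigma U$, a contradiction.

(3) We first treat $i=0$. For $j<\sigma$ we have $2jp\le F-p$, and the claim follows from \eqref{eq:T}. For $j=\sigma$, note also that $E_\sigma$ contains all of $[p,F-1]$. Together with (2), this case gives the inclusion ``$\subset$'' for every $i$.

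Next let $i=1$, and let $x\in E_j$ with $x\le2jp+D$. If $x\le2jp$, then $x\in jT$. If $x>F$, then $x\in\{0,2jp\}+[F+1,D]$, since $D\ge2F$.

In the remaining case $2jp<x\le F$, the number $x$ lies in the third range. So $x=F-y$ with $0\le y<p$ and $y\notin(\sigma-j)U$. We claim that some $\tau\in jU$ satisfies
\[
y+\tau\notin\sigma U\quad\text{and}\quad y+\tau<p .
\]
If $y\notin\sigma U$, take $\tau=0$. Otherwise $y\le\sigma m$. Then \eqref{eq:cancel} provides $\tau\in jU$ with $y+\tau\notin\sigma U$, and $y+\tau\le2\sigma m<p$. In both cases $x-\tau=F-(y+\tau)$ lies in $B$, so $x\in jT+B$.

Finally let $i\ge2$. By induction, $jT+(i-1)B$ contains $E_j\cap[0,F]$ and the interval $[F+1,X]$, where $X=2jp+(i-1)D\ge2F+1$. Adding $\{0\}\cup[F+1,D]$ to this interval gives $[F+1,X+D]$.
\end{proof}

We place the sets $E_j$ in different residue classes modulo $n:=\sigma+1$. Put
\[
\varphi:=nF+1,\qquad \iota_j(x):=j\varphi+nx,\qquad A\ :=\ \iota_0(B)\ \cup\ \iota_1(T).
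\]
Note that $\iota_j(x)\equiv j \pmod n$, and that
\[
\iota_j(x)+\iota_{j'}(x')=\iota_{j+j'}(x+x'),\qquad \iota_{j+n}(x)=\iota_j(x+\varphi).
\]

\begin{lem}\label{lem:sumsets}
For every $r\ge0$ there is a disjoint decomposition
\[
rA\ =\ \bigcup_{j=0}^{\sigma}\ \iota_j\bigl(E_j\cap[0,\,2jp+(r-j)D]\bigr).
\]
\end{lem}

\begin{proof}
The sets on the right lie in distinct classes modulo $n$. Those with $j>r$ are empty, because $D>2\sigma p$. Sorting sums by the number $J$ of summands from $\iota_1(T)$, we get
\[
rA\ =\ \bigcup_{J=0}^r\ \iota_J\bigl(JT+(r-J)B\bigr).
\]
By Lemma~\ref{lem:E}(3), the terms with $J\le\sigma$ give the right-hand side of the claim.

The other terms add nothing new. Write $J=j+ln$ with $0\le j\le\sigma$ and $l\ge1$. The corresponding term is the image under $\iota_j$ of $l\varphi+JT+(r-J)B$. The elements of this set exceed $F$, so they lie in $E_j$. They are at most
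\[
l\varphi+2Jp+(r-J)D\ =\ 2jp+(r-j)D+l(\varphi+2np-nD),
\]
and $\varphi+2np\le nD$ since $D\ge F+2p+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
\emph{The Cohen--Macaulay property.} Since $0,D\in B$, the ring $\fld[A]$ contains the linear forms $\theta_0=v$ and $\theta_1=u^{nD}v$. Consider the Ap\'ery sets
\[
\Ap_j\ :=\ \{e\in E_j:\ e-D\notin E_j\}.
\]
By Lemma~\ref{lem:E}(2) we have $E_j+D\subset E_j$. So $\Ap_j$ has exactly one element in each class modulo $D$, and each $x\in E_j$ is uniquely of the form $e+\alpha D$ with $e\in\Ap_j$ and $\alpha\ge0$. By Lemma~\ref{lem:sumsets}, the monomial $u^{\iota_j(x)}v^r$ lies in $\fld[A]$ precisely when
\[
r\ \ge\ \alpha+\kappa(j,e),\qquad\text{where}\quad \kappa(j,e):=j+\Bigl\lceil\frac{e-2jp}{D}\Bigr\rceil .
\]
Hence $\fld[A]$ is a free module over $\fld[\theta_0,\theta_1]$, with basis
\[
b_{j,e}\ :=\ u^{\iota_j(e)}v^{\kappa(j,e)},\qquad 0\le j\le\sigma,\quad e\in\Ap_j .
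\]
So it is Cohen--Macaulay of dimension two, and these monomials form a basis of the Artinian reduction $\AR=\fld[A]/(\theta_0,\theta_1)$.

\emph{The Gorenstein property.} By Lemma~\ref{lem:E}(1), the map $e\mapsto e':=F+D-e$ is a bijection from $\Ap_j$ to $\Ap_{\sigma-j}$. The integers $e-2jp$ and $e'-2(\sigma-j)p$ sum to $D+1$, and $\lceil z/D\rceil+\lceil(D+1-z)/D\rceil=2$ for every integer $z$. Therefore
\begin{equation}\label{eq:dual}
\kappa(j,e)+\kappa(\sigma-j,e')\ =\ \sigma+2\ =\ s .
\end{equation}
Applied to $b_{0,0}=1$, this shows that $b_{\sigma,F+D}$ is a basis element of degree $s$. In general it gives
\[
b_{j,e}\cdot b_{\sigma-j,e'}\ =\ b_{\sigma,F+D}.
\]
The socle of $\AR$ is spanned by monomials, since $\AR$ is $\Z^2$-graded. By the last identity, the only basis element in the socle is $b_{\sigma,F+D}$. Thus $\fld[A]$ is Gorenstein of socle degree $s$.

\emph{The $h$-vector.} Put $H_j:=|jT|$. For $e\in\Ap_j$ we have $e-2jp>-D$, so $\kappa(j,e)\ge j$. Equality holds if and only if $e\le2jp$, that is, $e\in jT$. All elements of $jT$ are smaller than $D$ and so belong to $\Ap_j$. Hence equality holds for exactly $H_j$ elements. By \eqref{eq:dual} we also have $\kappa(j,e)\le j+2$, with equality for exactly $H_{\sigma-j}$ elements. As $|\Ap_j|=D$, we obtain
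\begin{equation}\label{eq:h}
\sum_ih_it^i\ =\ \sum_{j=0}^\sigma t^j\Bigl(H_j+(D-H_j-H_{\sigma-j})\,t+H_{\sigma-j}\,t^2\Bigr).
\end{equation}
By \eqref{eq:T}, $H_j-H_{j-1}=2p+\delta_j$ for $2\le j\le\sigma$. So for $2\le i\le\sigma$,
\[
h_i\ =\ D+(H_i-H_{i-1})+(H_{s-i}-H_{s-i-1})\ =\ D+4p+\delta_i+\delta_{s-i}.
\]
The constant $C=D+4p$ takes every sufficiently large value as $D$ varies.

\emph{The quotient.} Let $I$ be the ideal generated by the monomials $u^av$ with $a\in A\setminus\iota_1(U)$, and let $j\le\sigma$. Write an element of $\iota_j(jU)$ as a sum of $j$ elements of $A$. Reduction modulo $n$ shows that all summands lie in $\iota_1(T)$. Since $jU\subset[0,p-1]$, they all lie in $\iota_1(U)$. So the monomials of degree $j$ outside $I$ are exactly those with exponent in $\iota_j(jU)$, and $\fld[A]/I$ agrees with $\fld[U]$ in degrees at most $\sigma$.
\end{proof}

The example in Section~\ref{sec:intro} is the case $s=6$, $U=\{0,1,5,25\}$, $p=201$, $F=1609$, $D=3219$. There $(H_0,\dots,H_4)=(1,206,614,1026,1443)$, and \eqref{eq:h} gives \eqref{eq:example}.

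\section{Cyclic covers}\label{sec:covers}

We turn to Theorem~\ref{thm:transfersmooth}, and recall the formulas for cyclic covers \cite[Section I.17]{BHPV}. Let $M$ be a line bundle of positive degree on a smooth connected curve $Y$, and let $f$ be a section of $eM$ with simple zeros. The equation $z^e=f$ defines a smooth connected cover $\pi\colon Y'\to Y$, with $z\in H^0(\pi^*M)$. Its canonical bundle is $\pi^*(K_Y+(e-1)M)$, and every line bundle $G$ on $Y$ satisfies
\[
H^0(Y',\pi^*G)\ =\ \bigoplus_{l=0}^{e-1}H^0(Y,G-lM)\,z^l .
\]

A first cover produces a finite family of line bundles that is closed under Serre duality and whose sections are generated by those of two bundles.

\begin{lem}\label{lem:base}
Let $\delta$ be the growth sequence of an admissible pair. There is a smooth connected curve $Y$ with globally generated line bundles $L$ and $N$ such that
\begin{enumerate}
\item $K_Y=(\sigma-1)L+N$;
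\item $H^0(jL)=H^0(L)^j$ and $H^0(jL+N)=H^0(L)^jH^0(N)$ for $0\le j\le\sigma$;
\item $h^0(jL)-2h^0((j-1)L)+h^0((j-2)L)=\delta_j$ for $2\le j\le\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:classical}(1) we may assume that the pair is $(T,M)$ with $T$ a curve, so that $\deg M>0$. By Bertini's theorem, $(\sigma+2)M$ has a section $f$ with simple zeros. Let $\pi\colon Y\to T$ be the cover $y^{\sigma+2}=f$, and put
\[
L:=\pi^*M,\qquad N:=\pi^*(K_T+2M).
\]
Then (1) holds. The bundle $K_T+2M$ is globally generated, because its degree is at least twice the genus of $T$.

For $j\le\sigma$ we have
\[
H^0(Y,jL)\ =\ \bigoplus_{l=0}^jH^0(T,(j-l)M)\,y^l .
\]
This gives (3) and the first half of (2). For the second half, let $j\ge1$ and write
\[
H^0(Y,jL+N)\ =\ \bigoplus_{l=0}^{\sigma+1}H^0\bigl(T,K_T+(j+2-l)M\bigr)\,y^l .
\]
The summands with $l\ge1$ lie in $y\,H^0(Y,(j-1)L+N)$. The summand with $l=0$ equals $H^0(M)H^0(K_T+(j+1)M)$ by Lemma~\ref{lem:classical}(2), since $H^1(K_T+jM)=0$. Now use induction on $j$.
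\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfersmooth}]
Take $Y,L,N$ from Lemma~\ref{lem:base}. For $0\le j\le\sigma-1$ and $\epsilon\in\{0,1\}$, put $M_{j,\epsilon}:=jL+\epsilon N$. These bundles are globally generated, and
\begin{equation}\label{eq:serre}
K_Y-M_{j,\epsilon}\ =\ M_{\sigma-1-j,\,1-\epsilon}.
\end{equation}
Let $G$ be a line bundle on $Y$ of sufficiently large degree $D$. Choose sections $f$ of $\sigma(G-L)$ and $f'$ of $2(G-N)$ whose zeros are simple and disjoint. Taking the two covers
\[
z^\sigma=f,\qquad w^2=f'
\]
in succession gives a smooth connected curve $\rho\colon X\to Y$. Its canonical bundle is
\[
K_X\ =\ \rho^*\bigl(K_Y+(\sigma-1)(G-L)+(G-N)\bigr)\ =\ \sigma\,\rho^*G .
\]

The section ring $R:=\bigoplus_{r\ge0}H^0(X,r\rho^*G)$ is a normal domain of dimension two, hence Cohen--Macaulay. Its canonical module is $\bigoplus_{r\in\Z}H^0(X,K_X+r\rho^*G)=R(\sigma)$. So $R$ is Gorenstein, and its Hilbert series has degree $\sigma$ as a rational function. We have
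\[
R_r\ =\ \bigoplus_{j,\epsilon}H^0\bigl(Y,\,(r-j-\epsilon)G+M_{j,\epsilon}\bigr)\,z^jw^\epsilon ,
\]
and the summands with $r<j+\epsilon$ vanish because $D>\deg M_{j,\epsilon}$. By Lemma~\ref{lem:classical}(2) and Lemma~\ref{lem:base}(2), the ring is generated by the subspaces $H^0(G)$, $H^0(L)z$ and $H^0(N)w$ of $R_1$. So $R$ is standard graded of socle degree $\sigma+2=s$, and it is the homogeneous coordinate ring of $X$ embedded by $\rho^*G$.

It remains to compute the $h$-vector. For $M=M_{j,\epsilon}$ and $i\ge1$ we have $h^0(iG+M)=iD+h^0(M)-h^1(M)$. Hence
\[
(1-t)^2\sum_{i\ge0}h^0(iG+M)\,t^i\ =\ h^0(M)+\bigl(D-h^0(M)-h^1(M)\bigr)t+h^1(M)\,t^2 .
\]
Call this polynomial $Q_{j,\epsilon}(t)$, so that $\sum_ih_it^i=\sum_{j,\epsilon}t^{j+\epsilon}Q_{j,\epsilon}(t)$. Let $P(t)=\sum_iP_it^i$ be the part of this sum with $\epsilon=0$. By \eqref{eq:serre} and Serre duality, the part with $\epsilon=1$ is $t^sP(1/t)$. For $2\le i\le\sigma-1$, Riemann--Roch and Lemma~\ref{lem:base}(3) give
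\begin{align*}
P_i\ &=\ h^0(iL)+D-h^0((i-1)L)-h^1((i-1)L)+h^1((i-2)L)\\
&=\ D+\deg L+\delta_i .
\end{align*}
If $3\le i\le s-3$, then both $i$ and $s-i$ lie in this range. Therefore
\[
h_i\ =\ P_i+P_{s-i}\ =\ 2D+2\deg L+\delta_i+\delta_{s-i}.\qedhere
\]
\end{proof}

\section{Open questions}\label{sec:open}

For normal domains, our results leave the socle degrees $6$ and $7$ undecided. The question there is whether $h_2\le h_3$ must hold. The construction of Section~\ref{sec:covers} controls the $h$-vector only from degree $3$ on, and the curves of Section~\ref{sec:monomial} are singular.

All our examples have $s>d$, so none of them is $F$-pure or has rational singularities. We do not know whether Conjecture~\ref{conj} holds for $F$-pure rings in odd characteristic, or for rational singularities in characteristic zero. In particular, nothing here decides whether the Lefschetz theorem of \cite{APPS} extends to odd characteristic.

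Finally, our valleys are shallow compared with the constant $C$, and the codimension $h_1$ is large. Gorenstein algebras of codimension at most three have unimodal $h$-vectors \cite{Sta78}. It would be interesting to find the smallest codimension of a counterexample, and to know how small $h_{\lfloor s/2\rfloor}/\max_ih_i$ can be for a Gorenstein domain.

\end{document}
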